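\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\begin{abstract}
Cheeger and Kleiner proved a $(1,1)$-Poincar\'e inequality for limits of
inverse systems of metric measure graphs obeying six axioms. We study how
far the sixth axiom, an exact continuity condition, can be relaxed. If it
fails at step $k$ by at most $\eps_k$, then $\sum\eps_k<\infty$ still gives
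the $(1,1)$-inequality, and $\sum\eps_k^2<\infty$ gives the
$(1,p)$-inequality for all $p>1$. Both conditions are sharp.

Under the first five axioms alone, any Poincar\'e inequality forces a
Carleson condition on the failure of Kirchhoff's law. This condition is also
sufficient when the sixth axiom holds up to a fixed small error, but not in
general. The same method shows that the doubling measures on $\R^n$ which
support a Poincar\'e inequality are exactly the $A_\infty$ weights.
\end{abstract}

\title[Sharp conditions for a Poincar\'e inequality]{Sharp conditions for a
Poincar\'e inequality on inverse limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\tableofcontents}

\section{Introduction}

A PI space is a metric measure space which is doubling and supports a
$(1,p)$-Poincar\'e inequality for some $p<\infty$; see \cite{HK}. Cheeger
and Kleiner \cite{CK} produced many such spaces, including those of Laakso
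\cite{L}, as limits $(X,d,\mu)$ of inverse systems of metric measure graphs
$$
X_0\stackrel{\pi_0}{\longleftarrow}X_1\stackrel{\pi_1}{\longleftarrow}
X_2\longleftarrow\cdots .
$$
Their main theorem gives a $(1,1)$-Poincar\'e inequality under six axioms,
which are recalled in Section \ref{s:prelim}. Axioms (1)--(5) concern
bounded geometry and compatibility. Axiom (6) imposes linear equations on the
weights of the edges, and an arbitrarily small perturbation can destroy it.
In this paper a {\bf system} is required to satisfy (1)--(5) only.

We attach two numbers to a vertex. The {\bf continuity defect} $\eps(w)$ is
the amount by which Axiom (6) fails at $w\in X_{k+1}$, and $\eps_k$ is its
supremum over $X_{k+1}$. The {\bf Kirchhoff defect} $\sigma(v)$ is the
relative difference between the weights entering and leaving $v$. The theorem
of \cite{CK} is the case $\eps_k\equiv0$ of our first result.

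\begin{theorem}\label{t:sum}
Let $X$ be the limit of a system.
\begin{itemize}
\item[(a)] If $\sum\eps_k<\infty$, then $X$ satisfies a $(1,1)$-Poincar\'e
inequality.
\item[(b)] If $\sum\eps_k^2<\infty$, then $X$ satisfies a $(1,p)$-Poincar\'e
inequality for every $p>1$.
\item[(c)] Suppose that for some $c>0$ and all $k$, over the interior of every
edge of $X_k$ there is a vertex $w\in X_{k+1}$ with $\eps(w)\ge c\eps_k$. Then
a $(1,1)$-Poincar\'e inequality implies $\sum\eps_k<\infty$, and a
$(1,p)$-Poincar\'e inequality for any $p<\infty$ implies
$\sum\eps_k^2<\infty$.
\end{itemize}
The constants in (a) and (b) depend only on $p$, the sum in question, and the
constants in Axioms (1)--(5).
\end{theorem}

Every sequence $\eps_k\in[0,1/4]$ is realized by a system as in (c), so
neither (a) nor (b) can be improved.

When the defects are unevenly distributed, a supremum is too crude. For a
vertex $v$ of $X_k$, let $|v|$ be the measure of its star. For an edge $e$ of
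$X_j$, let the {\bf cell} $Q_e$ be its inverse image in $X$. Consider the
Carleson condition
\begin{equation}\label{carleson}
\sup_{j}\ \sup_{e\subset X_j}\ \frac1{\mu(Q_e)}\sum_{k\ge j}\
\sum_{v\in X_k\text{ over }e}\sigma(v)^2\,|v|<\infty .
\end{equation}
We say that {\bf the graphs are admissible} if some sequence of measures on
them, not necessarily the given one, satisfies (4)--(6).

\begin{theorem}\label{t:iff}
Let $X$ be the limit of a system.
\begin{itemize}
\item[(a)] If $X$ is a PI space, then \eqref{carleson} holds. If
$\sigma\equiv0$, then $X$ is a PI space.
\item[(b)] There is $\eps_*>0$, depending only on the constants in the axioms,
such that in each of the following two cases $X$ is a PI space if and only if
\eqref{carleson} holds:
\begin{itemize}
\item[(A)] $\eps(w)\le\eps_*$ for all $w$;
\item[(B)] the graphs are admissible, and $\eps(w)\le\eps_*$ whenever
$\pi_k(w)$ has valence at least $3$.
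\end{itemize}
\item[(c)] If the graphs are admissible, then $X$ is a PI space if and only
if, for some $p<\infty$, the $p$-conductances of the inner cells
(Definition \ref{d:cond}) have a positive lower bound.
\end{itemize}
\end{theorem}

One would like \eqref{carleson} to characterize PI spaces among all systems.
This is false: in Section \ref{s:ex} we show that neither half of (B) can be
dropped. We also show that $\sigma\equiv0$ does not imply the inequality with
any universal exponent. Beyond Theorem \ref{t:sum}, we do not determine the
best exponent of a given system.

The proof of necessity is not confined to graphs. The simplest higher
dimensional system consists of the subdivisions of $\R^n$. If we allow it to
carry an arbitrary doubling measure, we get a complete answer.

\begin{theorem}\label{t:rn}
A doubling measure $\mu$ on $\R^n$ supports a $(1,p)$-Poincar\'e inequality
for some $p<\infty$ if and only if $d\mu=w\,dx$ with $w\in A_\infty$. Here all
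conditions are understood to hold uniformly over all balls.
\end{theorem}

The construction of \cite{CK} has been developed in several directions.
Schioppa used it to obtain mutually singular PI measures on one space
\cite{S1}. He also built PI spaces with arbitrarily large critical exponent
\cite{S2}, and relaxed the axioms in order to construct normal currents
\cite{S3}. Kleiner--Schioppa \cite{KS}, Cheeger--Eriksson-Bique \cite{CE} and
Anttila--Eriksson-Bique \cite{AE} vary the underlying spaces. We keep the
spaces and ask which measures work. Keith \cite{K} and Eriksson-Bique \cite{E}
characterize general PI spaces by families of curves, and the criterion of
\cite{E} is used in Section \ref{s:paths}.

For $n=1$, Theorem \ref{t:rn} follows from the theorem of
Bj\"orn--Buckley--Keith \cite{BBK}, which is also the model for Theorem
\ref{t:iff}(c). For general $n$, the ``if'' part is due to
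Fabes--Kenig--Serapioni \cite{FKS}. Absolute continuity of $\mu$ follows from
the solution of Cheeger's conjecture \cite{DR,DMR}; see \cite{BO} for a
quantitative result on planar measures with two Alberti representations. Our
proof of the $A_\infty$ property does not use these results. Condition
\eqref{carleson} is patterned on the descriptions of $A_\infty$ by
Fefferman--Kenig--Pipher \cite{FKP} and Buckley \cite{B}.

Averaging over fibers and lifting paths at random are both taken from
\cite{CK}. For necessity we use a subadditive cell energy, as in
homogenization \cite{DM,AS}. A Poincar\'e inequality keeps this energy between
two positive constants, while each defect makes it vary from one scale to the
next. The squares of the defects are therefore bounded by a telescoping sum.

\subsection*{Organization of the paper}
Section \ref{s:prelim} contains the axioms and notation.

In Section \ref{s:sum} we prove parts (a) and (b) of Theorem \ref{t:sum}.

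In Section \ref{s:nec} we introduce conductance and prove all the necessity
statements for graphs.

In Section \ref{s:paths} we give two sufficient conditions, which complete
parts (a) and (c) of Theorem \ref{t:iff}.

In Section \ref{s:flow} we use \eqref{carleson} to construct a flow close to
$\mu$, and deduce Theorem \ref{t:iff}(b).

Section \ref{s:ex} contains the examples, and Section \ref{s:rn} the proof of
Theorem \ref{t:rn}.

\section{Preliminaries}\label{s:prelim}

\subsection{PI spaces}
Except in Section \ref{s:rn}, the doubling and Poincar\'e conditions are
imposed, as in \cite{CK}, on balls of radius $r\le R$, with constants depending
on $R$. The {\bf $(1,p)$-Poincar\'e inequality} states that
$$
\fint_{B_r(x)}|u-u_{B_r(x)}|\,d\mu\le\tau r
\Big(\fint_{B_{\Lambda r}(x)}(\Lip u)^p\,d\mu\Big)^{1/p}
$$
for all Lipschitz $u$. Here $u_B=\fint_Bu\,d\mu$ is the average and $\Lip u$ is
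the pointwise Lipschitz constant. By \cite{K}, this is equivalent to the
version with upper gradients. Our spaces are proper, geodesic and doubling, so
by chaining balls it is enough to treat one value of $R$.

\subsection{The axioms and the two defects}
Fix an integer $m\ge2$ and constants $\Delta,\theta,C_0$; we call these the
{\bf data}. Put $\ell_k=m^{-k}$. Let $X_k'$ be $X_k$ with each edge cut into
$m$ equal parts.
\begin{enumerate}
\item $X_k$ is a connected graph with at least one edge and valence at most
$\Delta$. In its path metric $d_k$, each edge is isometric to $[0,\ell_k]$.
\item $\pi_k:X_{k+1}\to X_k'$ is open, simplicial, and isometric on edges.
\item The fibers of $\pi_k$ have diameter at most $\theta\ell_{k+1}$.
\item The measure $\mu_k$ has a constant density $a(e)>0$ on each edge $e$ of
$X_k$, and $a(e)\le C_0a(e')$ if $e,e'$ are adjacent.
\item $(\pi_k)_*\mu_{k+1}=\mu_k$.
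\end{enumerate}
For an edge $f$ of $X_{k+1}$, put $\kappa(f)=a(f)/a(\pi_kf)$. For a vertex $w$
of $X_{k+1}$ and edges $e,e'$ of $X_k'$ containing $\pi_k(w)$, put
$$
D(e,w)=\sum_{f\ni w,\ \pi_kf=e}\kappa(f),\qquad
\eps(w)=\max_{e,e'}|D(e,w)-D(e',w)| .
$$
By (5), $D(e,\cdot)$ is a probability measure on the fiber over either endpoint
of $e$. The remaining axiom of \cite{CK} is:
\begin{enumerate}
\setcounter{enumi}{5}
\item $\eps(w)=0$ for all $w$.
\end{enumerate}
When the graphs are admissible, $\lambda_k$ denotes a sequence of measures
satisfying (4)--(6), and $C_0$ is chosen to serve for $\lambda_k$ too.

Orient the edges of $X_0$ and pull the orientation back to every $X_k$. For a
function $b$ on edges, let $\dv b(v)$ be the sum of $b$ over the edges leaving
$v$, minus its sum over the edges entering $v$. A vertex is {\bf inner} if it
does not lie over a vertex of $X_0$. An edge, or its cell, is inner if both
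endpoints are. Put
$$
\sigma(v)=\frac{|\dv a(v)|}{\sum_{e\ni v}a(e)}
$$
if $v$ is inner, and $\sigma(v)=0$ otherwise. For each vertex $v$ of $X_k'$ we
fix an edge $e_v\ni v$ of $X_k'$.

\subsection{Elementary consequences}
Unless we say otherwise, $C$ and the constants in $\lesssim,\gtrsim,\approx$
depend only on the data and $p$. The following facts use only (1)--(5); see
\cite[Sections 2, 3]{CK}.

Paths in $X_k$ lift, with the same length and from any initial point, to $X_N$
for $N\ge k$ and to $X$. If $x_k$ is the image of $x\in X$ in $X_k$, then
$$
d_k(x_k,y_k)\le d(x,y)\le d_k(x_k,y_k)+\theta\ell_k .
$$
The spaces $X_k$ are uniformly doubling and converge to $X$ in the pointed
measured Gromov--Hausdorff sense. A cell of level $k$ has diameter
$\approx\ell_k$, and its measure is comparable to that of any ball of radius
$\ell_k$ centered in it. We have $\kappa\ge c_0$, where $c_0>0$ depends only on
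the data. Along a sequence of vertices lying over one another, the valence is
nondecreasing, so it increases at most $\Delta$ times. Finally, if $v$ is a
vertex of $X_j$, then
\begin{equation}\label{decay}
\sum_{w\in X_k\text{ over }v}|w|=m^{j-k}|v|\qquad(k\ge j).
\end{equation}

We identify sets and functions on $X_k$ with their pullbacks. For a Lipschitz
function $u$ on $X_k$, let $u'$ be its derivative along the oriented edges.
Then $\Lip u\le|u'|$ almost everywhere on $X$. When we work over an edge $e_0$
of $X_0$, the {\bf height} $h$ is the distance in $X_0$ from the initial vertex
of $e_0$. It is $1$-Lipschitz, and $h'=1$ over $e_0$.

\subsection{Carleson norms}
For a function $t\ge0$ on the vertices of all levels, let $\|t\|^2$ be the left
side of \eqref{carleson} with $t$ in place of $\sigma$. For $v\in X_k$, let
$t^{[J]}(v)$ be the maximum of $t(w)$ over the vertices $w$ whose level differs
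from $k$ by at most $J$, and whose fiber in $X$ is within $J\ell_k$ of that of
$v$. Then
\begin{equation}\label{near}
\|t^{[J]}\|\le C(J)\,\|t\| .
\end{equation}
Indeed, each $w$ is used boundedly often, and $|w|$ is comparable to $|v|$. The
vertices $w$ needed for an edge $e\subset X_j$ lie over boundedly many nearby
edges of level $\max(j-J,0)$.

\section{Proof of the Poincar\'e inequality for summable defects}\label{s:sum}

We prove Theorem \ref{t:sum}(a),(b). By H\"older's inequality we may assume
$1\le p\le2$. Put $q=1$ if $p=1$, and $q=2$ otherwise. Uniform Poincar\'e
inequalities pass to the limit \cite{C,K}, so it suffices to work on $X_N$ with
constants independent of $N$.

Let $u$ be Lipschitz on $X_N$. We define functions $u_k$ on $X_k$, linear on
edges, by downward induction. The function $u_N$ agrees with $u$ at the
vertices, and at a vertex $v$ of $X_k$,
$$
u_k(v)=\sum_{w\in\pi_k^{-1}(v)}D(e_v,w)\,u_{k+1}(w).
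$$
For an edge $e$ of $X_k$, put
$$
\xi(e)=\fint_{Q_e}u_{k+1}',\qquad s(e)=\max_{Q_e}|u_{k+1}'-\xi(e)|,\qquad
G(e)=\fint_{Q_e}|u_{k+1}'|^p-|\xi(e)|^p .
$$
Note that $G\ge0$. For edges of $X_k$, write $g\sim e$ if
$\dist(g,e)\le\theta\ell_k$. Let $M(e)$ be the maximum of $|u_{k+1}'|$ on the
cells $Q_{g'}$ such that $g'\sim g\sim e$ for some $g$.

\begin{lemma}\label{l:step}
For every $\eta>0$,
$$
|u_k'(e)|^p\le|\xi(e)|^p+\eta\sum_{g\sim e}G(g)+C(\eta)\,\eps_k^q\,M(e)^p .
$$
\end{lemma}

\begin{proof}
Let $v_0,\dots,v_m$ be the vertices of $X_k'$ along $e$, and let
$e_i=[v_{i-1},v_i]$. Then
$$
\ell_k\xi(e)=\sum_{i=1}^m\Big(\sum_{w\text{ over }v_i}D(e_i,w)u_{k+1}(w)
-\sum_{w\text{ over }v_{i-1}}D(e_i,w)u_{k+1}(w)\Big).
$$
If on the fiber over each $v=v_i$ we use $D(e_v,\cdot)$ instead, the sum
telescopes to $\ell_ku_k'(e)$. Each replacement costs at most $C\eps_k$ times
the oscillation of $u_{k+1}$ on the fiber.

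Two points of the fiber are joined by a path of at most $\theta$ edges, all
lying over edges $g\sim e$. The function $u_k$ has the same value at both ends.
So the oscillation can be estimated by integrating either $u_{k+1}'$ or
$u_{k+1}'-u_k'$. Write $M=M(e)$. The first choice gives
$|u_k'(g)-\xi(g)|\lesssim\eps_kM$ for all $g\sim e$, which settles the case
$p=1$. The second choice then gives
$$
|u_k'(e)-\xi(e)|\lesssim\eps_k\max_{g\sim e}s(g)+\eps_k^2M .
$$
Hence
$$
|u_k'(e)|^p\le|\xi(e)|^p+C\eps_kM^{p-1}\max_{g\sim e}s(g)+C\eps_k^2M^p .
$$
Let $1<p\le2$; we may assume $M>0$. On $[-M,M]$ the second derivative of
$|t|^p$ is at least $p(p-1)M^{p-2}$. Each cell of level $k+1$ in $Q_g$ has
relative measure at least $c_0/m$. Therefore $G(g)\gtrsim M^{p-2}s(g)^2$, and
the arithmetic--geometric mean inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sum}(a),(b)]
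Let $B=B_r(x)\subset X_N$ with $r\le1$. If $r\le\ell_N$, the inequality follows
from (1) and (4); see \cite[Lemma 3.1]{CK}. Otherwise choose $j<N$ with
$\ell_{j+1}<r\le\ell_j$. Let $U_j$ be the union of the edges of $X_j$ within
distance $\ell_j$ of $x_j$. Let $U_{k+1}$ be the union of the edges of $X_k$
within distance $(2\theta+1)\ell_k$ of $U_k$. Pulled back to $X_N$, these sets
satisfy
$$
B\subset U_j\subset\dots\subset U_N\subset B_{\Lambda r}(x),
$$
where $\Lambda$ depends only on the data.

Multiply the inequality of Lemma \ref{l:step} by $\mu(Q_e)$ and sum over
$e\subset U_k$. If $\eta$ is small in terms of the data, the terms involving
$G$ add up to at most $\sum_{g\subset U_{k+1}}\mu(Q_g)G(g)$. Since
$|\xi(g)|^p+G(g)=\fint_{Q_g}|u_{k+1}'|^p$, we obtain
$$
\int_{U_k}|u_k'|^p\le(1+C\eps_k^q)\int_{U_{k+1}}|u_{k+1}'|^p .
$$
Thus, for $j\le k\le N$,
$$
\|u_k'\|_{L^p(U_k)}\le H:=\exp\Big(C\sum_i\eps_i^q\Big)\|u'\|_{L^p(U_N)} .
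$$

On a cell $Q_e$ of level $k$ we have $|u_{k+1}-u_k|\lesssim\ell_kM(e)$. So
$\|u_{k+1}-u_k\|_{L^p(U_j)}\lesssim\ell_kH$. Also
$\|u-u_N\|_{L^p(U_j)}\lesssim\ell_NH$. Since $U_j$ is a connected union of
boundedly many edges of $X_j$, we have
$\|u_j-u_j(x_j)\|_{L^p(U_j)}\lesssim\ell_jH$. Adding these estimates gives
$\|u-u_j(x_j)\|_{L^p(B)}\lesssim rH$. With doubling, this is the required
inequality.
\end{proof}

\section{Conductance and necessity of the Carleson condition}\label{s:nec}

\subsection{Shifted cells}
We need a nested family of sets which contain the vertices well inside them.
It comes from a version of the one-third trick. Since $m^k\equiv\pm1$ modulo
$m+1$, each edge of $X_k$ contains exactly one point with height in
$\frac1{m+1}+\ell_k\Z$. This point is at distance at least $\ell_k/(m+1)$ from
both endpoints. Cut $X_k$ at all these points, and let the {\bf shifted cell}
$S_v\subset X$ be the inverse image of the closed piece containing $v$.

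Cut points of $X_k$ lift to cut points of $X_{k+1}$. Hence $S_v$ is a union,
with null overlaps, of shifted cells of the next level, called its children. We
call $S_v$ inner if $v$ is inner. Its children are then inner as well.

\begin{definition}\label{d:cond}
The {\bf $p$-conductance} of an inner cell or inner shifted cell $S$ is
$$
\C_p(S)=\inf_\psi\fint_S|1+\psi'|^p\,d\mu\ \in[0,1].
$$
The infimum is over Lipschitz functions $\psi$ on some $X_N$ which vanish
outside $S$.
\end{definition}

Suppose that $S$ is a union of such sets $S_i$ with null overlaps, and put
$p_i=\mu(S_i)/\mu(S)$. Let $\phi$ be a competitor for $S$ with constant
derivative $s_i$ on $S_i$. The competitors $\phi+\sum(1+s_i)\psi_i$ show that
\begin{equation}\label{subadd}
\C_p(S)\le\sum_ip_i\,|1+s_i|^p\,\C_p(S_i).
\end{equation}

In the rest of this section, constants may also depend on the constants of the
Poincar\'e inequality.

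\begin{lemma}\label{l:coercive}
If $X$ satisfies a $(1,p)$-Poincar\'e inequality, then $\C_p(S)\gtrsim1$ for
all $S$.
\end{lemma}

\begin{proof}
Let $S$ have level $k$. Then $I=h(S)$ is an interval of length $\ell_k$, at
distance at least $\ell_k/(m+1)$ from $\{0,1\}$, and $h$ maps the boundary of
$S$ into $\partial I$. Choose a lift $\gamma:[0,1]\to X$ of the underlying edge
of $X_0$ with $\gamma(I)\subset S$. Let $r=\ell_k/n$, where $n$ is a large
integer. Let $t_0<\dots<t_J$ run from $\min I-2r$ to $\max I+2r$ in steps of
$r$, and put $B_i=B_r(\gamma(t_i))$.

Let $u=h+\psi$ for a competitor $\psi$. The balls $B_0$ and $B_J$ miss $S$, so
$u_{B_J}-u_{B_0}\ge\ell_k$. On the other hand,
$$
|u_{B_{i+1}}-u_{B_i}|\lesssim
r\Big(\fint_{B_{2\Lambda r}(\gamma(t_i))}(\Lip u)^p\Big)^{1/p}.
$$
All but $O(\Lambda)$ of the balls on the right lie in $S$, and $\Lip u\le1$ off
$S$. Summing over $i$ and using doubling, we get
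$$
\ell_k\le C\ell_k/n+C(n)\,\ell_k\Big(\fint_S|1+\psi'|^p\Big)^{1/p},
$$
with $C$ independent of $n$. Take $n\ge2C$.
\end{proof}

This proves the ``only if'' part of Theorem \ref{t:iff}(c).

\subsection{The Carleson condition}

\begin{proposition}\label{p:nec}
If $X$ is a PI space, then $\|\sigma\|<\infty$.
\end{proposition}

\begin{proof}
We may assume $p\ge2$. Let $S=S_v$ be inner of level $k$, with children $S_i$.
Write $E=\C_p(S)$, $E_i=\C_p(S_i)$ and $E_*=\sum p_iE_i$. By \eqref{subadd},
$E\le E_*$. Hence
\begin{equation}\label{gap}
\delta_S:=\sum p_i(E_i+E_i^2)-(E+E^2)\ \ge\ (E_*-E)+\sum p_i(E_i-E_*)^2 .
\end{equation}

Cut $h(S)$ into $m$ equal intervals. On $S$, let $\phi$ be the function of the
height which vanishes at both ends of $h(S)$ and has slope $1$ on the first
interval, $-1$ on the last, and $0$ between. Extend $\phi$ by zero. It has a
constant slope $s_i$ on each child. Moreover $\phi(v)\ge\ell_k/(m+1)$, and
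$\int\phi'\,d\mu=-\phi(v)\dv a(v)$. Therefore
$$
\sigma(v)\le(m+1)\Big|\sum p_is_i\Big| .
$$

Apply \eqref{subadd} to $t\phi$, where $|t|\le1$. Since $p\ge2$, this gives
$$
E\le E_*+pt\sum p_iE_is_i+Ct^2 .
$$
Choosing $t=\pm(E_*-E)^{1/2}$, or letting $t\to0$ if $E_*=E$, we find
$(\sum p_iE_is_i)^2\lesssim\delta_S$. By \eqref{gap} and the Cauchy--Schwarz
inequality, $E_i$ can be replaced here by $E_*$. Lemma \ref{l:coercive} gives
$E_*\gtrsim1$, and so
$$
\sigma(v)^2|v|\lesssim\mu(S)\,\delta_S .
$$
The sum of the right side over an inner shifted cell $S_0$ and all its
descendants telescopes, and is at most $2\mu(S_0)$.

Now let $e$ be an edge with endpoints $v_0,v_1$. For $v$ over $e$ we have
$S_v\subset S_{v_0}\cup S_{v_1}$. Sum the preceding bound over the maximal
inner shifted cells in this union. Their total measure is $\lesssim\mu(Q_e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sum}(c)]
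If $w\in X_{k+1}$ lies over the interior of an edge $e$ of $X_k$, then
$\sigma(w)\ge\eps(w)/2$ and $|w|\approx\mu(Q_e)$. So Proposition \ref{p:nec}
gives the assertion about $\sum\eps_k^2$.

For $p=1$, let $e$ be inner and choose such a $w$ with $\eps(w)\ge c\eps_k$.
Let $e',e''$ be the edges of $X_k'$ entering and leaving $v=\pi_k(w)$. Define
$u$ over $e$, linear on the edges of $X_{k+1}$, as follows. It equals $0$ at
the vertices lower than $v$, and $\ell_k$ at those higher than $v$. On the
fiber over $v$, it takes one of these two values at $w$ and the other value
elsewhere. The two choices give
$$
\fint_{Q_e}|u'|=1\pm\big(D(e',w)-D(e'',w)\big).
$$
The function $u-h$ has one and the same value on both end fibers. So
\eqref{subadd} yields $\C_1(Q_e)\le(1-c\eps_k)\max_f\C_1(Q_f)$, where $f$ runs
over the edges of $X_{k+1}$ over $e$. By iteration,
$\C_1(Q_e)\le\prod_{i\ge k}(1-c\eps_i)$. Now apply Lemma \ref{l:coercive}.
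\end{proof}

\section{Two sufficient conditions using paths}\label{s:paths}

We use the following result of Eriksson-Bique \cite[Theorem 1.2]{E}. A
complete, locally doubling space satisfies a local $(1,p)$-Poincar\'e
inequality for some $p<\infty$ if there are $C_1\ge1$ and
$\delta_1,\delta_2\in(0,1)$ with the following property. Whenever
$0<r=d(x,y)\le1$ and a Borel set $E$ has density less than $\delta_1$ in
$B_{C_1r}(x)$, there are $T\le C_1r$, a compact set $K$ with
$\{0,T\}\subset K\subset[0,T]$, and a $1$-Lipschitz map $\gamma:K\to X$, such
that
$$
\gamma(0)=x,\qquad\gamma(T)=y,\qquad|[0,T]\setminus K|<\delta_2r,\qquad
\gamma^{-1}(E)\subset\{0,T\}.
$$

Given $\eta\in(0,1)$ and $x,y\in X$ with $0<r=d(x,y)\le1$, define $k$ by
$\ell_k\le\eta r<m\ell_k$. Let $\Gamma$ be a shortest edge path in $X_k$
between vertices nearest to $x_k$ and $y_k$. Its number of edges $J$ satisfies
$|J\ell_k-r|\le(\theta+1)\ell_k$. In particular, $J\approx1/\eta$ for small
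$\eta$.

\begin{lemma}\label{l:crit}
Suppose that there are $\eta,\alpha\in(0,1)$ such that the following holds for
all such $x,y$ and all large $N$. If $U$ is a union of edges of $X_N$ with
$\mu(U\cap Q_e)\le\alpha\mu(Q_e)$ for every edge $e$ of $\Gamma$, then some
path from $x_N$ to $y_N$ satisfies
\begin{equation}\label{cheap}
\int\big(\eta+(1-\eta)1_U\big)\,ds\le(1-\eta)r .
\end{equation}
Then $X$ is a PI space.
\end{lemma}

\begin{proof}
Take $C_1>1/\eta$ so large that $B=B_{C_1r}(x)$ contains the cells of $\Gamma$.
Given $E$, choose an open set $O\supset E\cap B$ of density less than
$\delta_1$ in $B$. Let $U_N$ be the union of the cells of level $N$ contained
in $O$. If $\delta_1$ is small, the hypothesis applies to $U_N$. The resulting
path has length at most $r/\eta$, of which at most $(1-\eta)r$ lies in $U_N$.

Lift it to a unit speed path $\gamma_N$ in $X$ starting at $x$. Along a
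subsequence, the lengths converge to some $T$, and the paths converge to a
$1$-Lipschitz path $\gamma:[0,T]\to B$ from $x$ to $y$. If $t<T$ and
$\gamma(t)\in O$, then $\gamma_N(t)\in U_N$ for large $N$. By Fatou's lemma,
$|\gamma^{-1}(O)|\le(1-\eta)r$. Take
$K=\{0,T\}\cup\gamma^{-1}(X\setminus O)$ and $\delta_2=1-\eta/2$.
\end{proof}

\subsection{Flows}
A {\bf flow} is a sequence of measures $\nu_k$ on the graphs $X_k$ which
satisfies (4), with some constant, and (5), and which obeys Kirchhoff's law in
the following sense. For some $L$, the densities $b$ satisfy $\dv b=0$ at every
vertex of level at least $L$ which does not lie over a vertex of $X_L$. We write
$\nu$ for the limit measure.

\begin{proposition}\label{p:flow}
Let $\nu$ be a flow. Suppose that for every $\alpha'>0$ there is $\alpha>0$
such that $\mu(U)\le\alpha\mu(Q)$ implies $\nu(U)\le\alpha'\nu(Q)$, for every
cell $Q$ and every finite union of cells $U\subset Q$. Then $(X,d,\mu)$ is a PI
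space.
\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma \ref{l:crit}. Take $\eta$ so small that
$k\ge L$. For an edge $e$ of $\Gamma$ and a vertex $w\in X_N$ over an endpoint
of $e$, put
$$
P_e(w)=\frac1{b(e)}\sum_{f\ni w,\ f\text{ over }e}b(f).
$$
This is a probability measure on each end fiber. By (1), (2) and (4),
consecutive edges $e,e'$ satisfy $P_e\le A_1P_{e'}$ on their common fiber, with
$A_1\ge1$ independent of $k$ and $N$.

Lift $\Gamma$ to $X_N$ at random. Start with the distribution $P_e$ of the
first edge. At each vertex, choose among the possible continuations with
probability proportional to $b$. Suppose that the lift enters the part over $e$
with distribution $P_e$. Since $\dv b=0$ over the interior of $e$, it uses each
edge $f$ there with probability $b(f)/b(e)$, and it exits with distribution
$P_e$. By positivity and induction along $\Gamma$, our random lift uses $f$
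with probability at most $A_1^Jb(f)/b(e)$. Its expected length in $U$ is
therefore at most
$$
A_1^J\ell_k\sum_{e\subset\Gamma}\frac{\nu(U\cap Q_e)}{\nu(Q_e)} .
$$
This is at most $\eta r$ if $\alpha$ is small in terms of $\eta$.

Choose a lift satisfying this bound. Join its ends to $x_N$ and $y_N$ by paths
of length at most $(\theta+1)\ell_k$. The left side of \eqref{cheap} is then at
most $C\eta r$, which suffices for small $\eta$.
\end{proof}

If $\sigma\equiv0$, we may take $\nu=\mu$. With Proposition \ref{p:nec}, this
proves Theorem \ref{t:iff}(a).

\subsection{Conductance}

\begin{proof}[Proof of Theorem \ref{t:iff}(c)]
It remains to show that a bound $\C_p\ge c>0$ on inner cells implies the
hypothesis of Lemma \ref{l:crit}. We choose small constants $t$, $\eta$,
$\alpha$, in this order. Let $u$ be the distance from $x_N$ in $X_N$ for the
length element in \eqref{cheap}. Then $u$ is $1$-Lipschitz, and $|u'|\le\eta$
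almost everywhere off $U$. Suppose that $u(y_N)>(1-\eta)r$.

Let $u_j$ be the average of $u$ over the fibers of $X_N\to X_j$ with respect to
$\lambda_N$. The measures $\lambda_k$ satisfy (6). So $u_j$ is $1$-Lipschitz,
and $u_j'$ is the fiber average of $u'$; see \cite[Section 5]{CK}. Also
$|u_j-u|\le\theta\ell_j$. Hence $u_k$ increases by at least $(J-C)\ell_k$ along
$\Gamma$. After possibly replacing $u$ by $-u$, the $\lambda_N$-average of $u'$
over some cell of $\Gamma$ is therefore at least $1-C\eta$. On that cell,
$\psi=h-u$ satisfies $0\le\psi'\le2$, and $\psi'$ has $\lambda_N$-average at
most $C\eta$.

Choose an inner cell $Q_e$ of level $n=k+2$ inside it, and $i$ with
$\theta m^{-i}\le t/2$. The fiber average $h-u_{n+i}$ of $\psi$ varies by at
most $C(i)\eta\ell_n$ on each component of the inverse image of $e$ in
$X_{n+i}$. For small $\eta$ we can thus subtract a constant over each component
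and arrange that $|\psi|\le t\ell_n$ on $Q_e$.

Now truncate $\psi$ between $\pm\dist(h,h(\partial e))$ and extend it by zero.
This changes $\psi$ on a part of $Q_e$ of relative $\mu$-measure at most $2t$,
and preserves $|\psi'|\le2$. On the rest of $Q_e$ we have $1-\psi'=u'$. The
competitor $-\psi$ gives
$$
c\le\C_p(Q_e)\le\eta^p+3^p(2t+C\alpha),
$$
which is false for small $t,\eta,\alpha$.
\end{proof}

\section{Construction of a flow and proof of Theorem \ref{t:iff}(b)}
\label{s:flow}

Assume $\|\sigma\|<\infty$ and either (A) or (B). We construct a flow to which
Proposition \ref{p:flow} applies. The number $\eps_*$ will be subject to
finitely many smallness conditions, each depending only on the data.

\subsection{Removing the large defects}
Call $w$ {\bf bad} if $\eps(w)>\eps_*$. Then $\|1_{\rm bad}\|<\infty$. Indeed,
in case (A) there are no bad vertices. In case (B), the vertices which are not
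inner are handled by \eqref{decay}. An inner bad vertex $w$ projects to a
vertex $v$ of $X_k'$ with one entering edge $e'$ and one leaving edge $e''$.
From
$$
\dv a(w)=a(e'')D(e'',w)-a(e')D(e',w)
$$
we get $\eps_*<\eps(w)\lesssim\sigma(w)+\sigma(v)$, where $\sigma(v)=0$ if $v$
is a subdivision vertex. Now use \eqref{near}.

In case (A), put $\chi=0$ and $\tilde\kappa=\kappa$. In case (B), let
$Z_k\subset X_k'$ be the image of the bad vertices of $X_{k+1}$. For edges $e$
of $X_k'$ and $f$ over $e$, put
$$
\chi(e)=\max\big(0,\,1-\eps_*\dist(e,Z_k)/\ell_{k+1}\big),\qquad
\tilde\kappa(f)=(1-\chi(e))\kappa(f)+\chi(e)\kappa^\lambda(f).
$$
Here $\kappa^\lambda$ is formed from the measures $\lambda_k$. In both cases
$\tilde\kappa\ge c_0$, and $\tilde\kappa$ sums to $1$ over each edge of $X_k'$.
Let $\tilde D$ be formed from $\tilde\kappa$. The function $\chi$ equals $1$ on
the edges meeting $Z_k$, and it changes by at most $\eps_*$ between adjacent
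edges. Hence, at every vertex $w$,
\begin{equation}\label{small}
|\tilde D(e,w)-\tilde D(e',w)|\le2\eps_* .
\end{equation}

\subsection{Solving the divergence equation locally}
Fix $L$ with $m^{L+1}\ge2\theta+4$. For $k\ge L$ and an edge $g$ of $X_{k-L}$,
let $Y_g$ be the subgraph of $X_{k+1}$ spanned by the vertices over the
interior of $g$. It has boundedly many edges. Let $\pi_*$ denote summation over
the fibers of $\pi_k$, for functions on edges or on vertices. It commutes with
$\dv$.

\begin{lemma}\label{l:div}
Let $q$ be a function on the vertices of $Y_g$ with $\pi_*q=0$. If $\eps_*$ is
small, there is a function $z$ on the edges of $Y_g$ with $\dv z=q$,
$\pi_*z=0$ and $\max|z|\lesssim\max|q|$.
\end{lemma}

\begin{proof}
Two vertices of $Y_g$ in one fiber are joined within $Y_g$. To see this, take a
path in $X_k'$ on which the height is monotone, from their common image to a
vertex as close as possible to the middle height of $g$. Lift it from both
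vertices, and join the ends using (3). By the choice of $L$, all of this stays
in $Y_g$.

Hence $\dv z_1=q$ for some $z_1$ with $\max|z_1|\lesssim\max|q|$. The function
$\pi_*z_1$ is divergence free. Put $z_2(f)=\tilde\kappa(f)(\pi_*z_1)(\pi_kf)$.
Then $\pi_*(z_1-z_2)=0$, and by \eqref{small},
$$
\max|\dv z_2|\le C\eps_*\max|q|\le\tfrac12\max|q| .
$$
So $z_1-z_2$ solves the problem up to an error of half the size, which again
has zero fiber sums. Iterate and sum.
\end{proof}

\subsection{The inductive construction}
Call a vertex of level at least $L$ {\bf constrained} if it does not lie over a
vertex of $X_L$. Given densities $b$, put $F=b/a$ and
$$
R(v)=\max_{e,e'\ni v}\frac{b(e)}{b(e')},\qquad
\omega(v)=\max_{e,e'\ni v}\log\frac{F(e)}{F(e')} .
$$
At subdivision vertices, $R=1$ and $\omega=0$. Let
$$
A=3C_0(3/c_0)^{L+\Delta+2}.
$$
Put $b=a$ on $X_0,\dots,X_L$. Suppose that $b>0$ has been defined on $X_k$,
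$k\ge L$, with $\dv b=0$ at the constrained vertices and $R\le A$ everywhere.
In particular, $\omega\le\log(AC_0)$.

On $X_{k+1}$, begin with $b^\circ(f)=\tilde\kappa(f)\,b(\pi_kf)$, so that
$\pi_*b^\circ=b$. At a constrained vertex $w$ with image $v$,
\begin{equation}\label{div1}
\dv b^\circ(w)=\sum_{e\ni v}\pm b(e)\big(\tilde D(e,w)-\tilde D(e_v,w)\big)
=O(\eps_*)\,b(e_v).
\end{equation}
If $\chi$ vanishes on the edges at $v$, the same sum equals
$$
\sum_{e\ni v}\pm\big(F(e)-F(e_v)\big)a(e)\big(D(e,w)-D(e_v,w)\big)
+F(e_v)\big(\dv a(w)-D(e_v,w)\dv a(v)\big).
$$
In that case, therefore,
\begin{equation}\label{div2}
|\dv b^\circ(w)|\lesssim\big(\eps_*\omega(v)+\sigma(w)+\sigma(v)\big)\,b(e_v).
\end{equation}

We correct $b^\circ$ in two stages. First, for each vertex $v$ of $X_k$ lying
over a vertex of $X_{k-L}$, we apply one of two rules.
\begin{itemize}
\item[(I)] Suppose $\omega(v)\le1$. If $v$ is constrained, then for each $w$
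over $v$ change the value on one lift of $e_v$ containing $w$, so that the
divergence at $w$ vanishes. If $v$ is not constrained, do nothing.
\item[(II)] Suppose $\omega(v)>1$. For each $w$ over $v$ and each $f\ni w$,
multiply $b^\circ(f)$ by $\tilde D(e_v,w)/\tilde D(\pi_kf,w)$.
\end{itemize}
Rule (I) preserves $\pi_*b^\circ$, because the divergences over a constrained
$v$ sum to zero. After rule (II), the edges at $w$ over $e$ have total weight
$b(e)\tilde D(e_v,w)$. So this rule also preserves $\pi_*b^\circ$, and it
removes the divergence over a constrained $v$. Its relative effect is
$O(\eps_*)$, and hence also $O(\eps_*\omega(v))$.

Second, in each $Y_g$ we use Lemma \ref{l:div} to remove the divergence at the
constrained vertices, taking $q=0$ at the other vertices. This does not touch
the edges treated in the first stage. Call the result $b$, and write
$$
b(f)=b^\circ(f)\big(1+t(f)\big).
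$$
Then $b$ on $X_{k+1}$ projects to $b$ on $X_k'$, and $\dv b=0$ at all
constrained vertices.

The values of $b$ on the edges of $X_k$ over $g$ are comparable, since
$R\le A$. So \eqref{div1} gives $|t|\lesssim\eps_*$, and we may assume
$|t|\le1/2$. Suppose that $f$ lies over $g$, and that $\chi$ vanishes on all
edges of $X_k'$ meeting the inverse image of $g$. Then \eqref{div2} gives
\begin{equation}\label{tbound}
|t(f)|\lesssim\max_{v\in X_k\text{ over }g}\big(\sigma(v)+\eps_*\omega(v)\big)
+\max_{w\in X_{k+1}\text{ over }g}\sigma(w).
\end{equation}

It remains to check that $R(w)\le A$. Follow $w$ back to a subdivision vertex
or to a vertex of $X_L$, where $R\le C_0$. Any one step multiplies $R$ by at
most $3/c_0$. At most $L+1$ steps use neither rule. A step using rule (I)
starts from $R\le3C_0$. A step using rule (II) does not increase $R$ unless the
valence increases, and this happens at most $\Delta$ times. Counting from the
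last use of rule (I), if there is one, we get $R(w)\le A$. This completes the
induction and defines a flow $\nu$.

\subsection{Comparison of the two measures}
For a vertex $w$ of $X_{k+1}$, put
$$
\rho(w)=\max_{f\ni w}\Big|\log\frac{F(f)}{F(\pi_kf)}\Big| ,
$$
and put $\rho=0$ on $X_0$. For $k\ge L$ the quotient equals
$(1+t(f))\tilde\kappa(f)/\kappa(f)$, and for $k<L$ it equals $1$. Thus
$\rho\lesssim1$.

\begin{lemma}\label{l:rho}
If $\eps_*$ is small, then $\|\rho\|<\infty$.
\end{lemma}

\begin{proof}
Replace $\rho$ and $\omega$ by zero above some level $N$, so that their norms
are finite. By \eqref{tbound} and \eqref{near},
$$
\|\rho\|\le C\|\sigma\|+C\eps_*\|\omega\|+C(\eps_*)\|1_{\rm bad}\| .
$$
Next, $\omega(w)\le\omega(\pi_kw)+2\rho(w)$. Let $v\in X_k$ lie over an edge
$e$ of $X_j$, and let $v_i$ be its image in $X_i$. Then
$$
\omega(v)\le C\,1_{\{v_j\in\partial e\}}+2\sum_{0\le n<k-j}\rho(v_{k-n}),
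$$
where $\rho(v_i)=0$ if $v_i$ is not a vertex of $X_i$. Take the $\ell^2$ norm
over all $v$ over $e$, with weights $|v|/\mu(Q_e)$. By \eqref{decay}, the first
term has norm $O(1)$, and the term with index $n$ has norm at most
$2m^{-n/2}\|\rho\|$. Hence $\|\omega\|\le C(1+\|\rho\|)$. For small $\eps_*$ we
can absorb the term $C\eps_*\|\omega\|$ and let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:iff}(b)]
Necessity is Proposition \ref{p:nec}. For sufficiency, we check the hypothesis
of Proposition \ref{p:flow} by a standard argument for weights.

Let $F_k$ be the function on $X$ equal to $F(e)=\nu(Q_e)/\mu(Q_e)$ on each cell
$Q_e$ of level $k$. The quotient $z=F_{k+1}/F_k$ has $\mu$-average $1$ on such
a cell. Since $|\log z|\lesssim1$, we have $-\log z\le1-z+C(\log z)^2$. So
Lemma \ref{l:rho} provides $K<\infty$ such that
$$
\fint_Q\log(F_j/F_N)\,d\mu\le K
$$
for all cells $Q$ of level $j$ and all $N\ge j$. Let $U\subset Q$ be a finite
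union of cells with $\mu(U)\le\mu(Q)/2$. Jensen's inequality on $U$ and on
$Q\setminus U$ gives
$$
K\ge\tfrac12\log\frac{\nu(Q)}{\nu(Q\setminus U)}-\log2 .
$$
Thus $\nu(U)\le(1-\beta)\nu(Q)$, where $\beta=\frac14\exp(-2K)$.

Now let $\zeta=c_0/(2m)$ and suppose $\mu(U)\le\zeta^n\mu(Q)$. For
$1\le i\le n$, let $\Omega_i$ be the union of the maximal subcells of $Q$ in
which $U$ has $\mu$-density greater than $\zeta^i$. By comparison with its
parent, a maximal cell of $\Omega_{i+1}$ has $U$-density at most $\zeta^i/2$.
So $\Omega_i$ fills at most half of it, and
$\nu(\Omega_i)\le(1-\beta)\nu(\Omega_{i+1})$. Since $U\subset\Omega_1$, we get
$\nu(U)\le(1-\beta)^{n-1}\nu(Q)$, as required.
\end{proof}

\section{Construction of examples}\label{s:ex}

In all the examples, $X_0=[0,1]$.

\subsection{Diamonds}

\begin{example}
Let $m=4$. Replace the middle half of each edge $e$ of $X_k$ by two parallel
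arcs of two edges each. Put $\kappa=\frac12,\frac12$ over the second quarter of
$e$, and $\kappa=\frac12\pm t(e)$ over the third, where $|t(e)|\le1/4$. Axioms
(1)--(5) hold. We have $\eps=|t(e)|$ at the midpoints of the two arcs, and
$\eps=0$ elsewhere. The choice $t(e)=\eps_k$ realizes the situation of Theorem
\ref{t:sum}(c). For an arbitrary choice of $t$, case (B) of Theorem \ref{t:iff}
applies.
\end{example}

\subsection{Graphs which are not admissible}

\begin{example}
We construct a system with $\|\sigma\|<\infty$ and
$\|1_{\{\eps\ne0\}}\|<\infty$, and with $\eps(w)=0$ whenever $\pi_k(w)$ has
valence at least $3$, whose limit is not a PI space.

Let $m=3$. Edges are either live or dead, and $X_0$ is live. If $k$ is not a
square, let $X_{k+1}=X_k'$. If $k$ is a square, start from two copies of
$X_k'$, called sheets $0$ and $1$. Over a dead edge of $X_k$, glue the sheets
at one subdivision vertex. Over the middle third of a live edge, add an edge
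running from sheet $0$ to sheet $1$. Put $\kappa=1/3$ on the three edges over
that middle third, and $\kappa=1/2$ on all other edges. The added edges are
dead, and every other edge inherits its type.

Axioms (1)--(5) hold, since valences and ratios of weights do not change over
an existing vertex. Axiom (6) fails only over the interiors of live edges, at
steps where $k$ is a square. Each such step multiplies the live measure in
every cell by $8/9$. This gives $\|1_{\{\eps\neq0\}}\|<\infty$. Since $\sigma$
does not change over an existing vertex, \eqref{decay} then gives
$\|\sigma\|<\infty$.

Let $e$ be a live inner edge of $X_{i^2+1}$. For $j>i$, define $\psi_j$ on
$X_{j^2+1}$, linear on edges, as follows. It equals $\ell_{j^2+1}$ at those
vertices of sheet $1$ which lie over $e$ and over the interior of a live edge
of $X_{(j-1)^2+1}$. It vanishes at all other vertices. Then $|\psi_j'|\le1$.
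Off a subset of $Q_e$ of relative measure at most $2\cdot3^{1-2j}$, the
function $\psi_j'$ is the indicator of the edges added at step $j^2$. These
edges, for $j>i$, partition $Q_e$ up to a null set. The competitors
$-\sum_{i<j\le n}\psi_j$, with $n\to\infty$, give
$$
\C_p(Q_e)^{1/p}\le\sum_{j>i}(2\cdot3^{1-2j})^{1/p}.
$$
For every $p$ this tends to $0$ as $i\to\infty$. By Lemma \ref{l:coercive}, $X$
is not a PI space.
\end{example}

\subsection{Measures with bottlenecks on Laakso graphs}
Let $m=2$. Choose {\bf blocks} of levels $\{k+1,\dots,k+n\}$, with $n\ge3$ odd
and the intervals $[k,k+n]$ disjoint. If $j$ is in a block, let $X_j$ be two
copies of $X_{j-1}'$ glued at the subdivision vertices. Otherwise let
$X_j=X_{j-1}'$. A point is described by its height $t$ and one bit for each
level $j$ in a block. The bit of level $j$ can be switched at the odd multiples
of $\ell_j$. These graphs are admissible, as the uniform measures show.

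Fix $0<\beta\le1/4$. For a word $z\in\{0,1\}^n$ with $|z|$ ones, put
$$
P(z)=\tfrac12\beta^{|z|}(1-\beta)^{n-|z|}
+\tfrac12\beta^{n-|z|}(1-\beta)^{|z|}.
$$
Switching one bit changes $P$ by a factor of at most $1/\beta$.

To each block we attach a function $\phi$ on $X_{k+n}$, linear on edges. At a
vertex, $\phi$ is the majority value of the bits of the block, or $1/2$ if the
gluing makes this value ambiguous. Then $|\phi'|\le1/\ell_{k+n}$. Moreover,
$\phi'=0$ unless $|z|=(n\pm1)/2$, and these words have total $P$-measure at
most $2^n\beta^{(n-1)/2}$.

\begin{example}
Take blocks of unbounded length, and let $\mu$ be the product of $dt$ and the
measures $P$ of all the blocks. Then (1)--(5) hold and $\sigma\equiv0$, so $X$
is a PI space. On every cell of level $k$, the function $\phi$ equals $0$ on
about half of the measure and $1$ on about half, if $n$ is large and
$\beta<1/4$. On the other hand,
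$$
\ell_k^p\fint|\phi'|^p\le2^{n(p+1)}\beta^{(n-1)/2}
$$
on each such cell. So the $(1,p)$-Poincar\'e inequality fails if
$\beta<4^{-p-1}$.
\end{example}

\begin{example}
We perturb the last example so that $\|\sigma\|<\infty$ but $X$ is not a PI
space. Take $\beta=2^{-10}$, and use $2^{9n}$ blocks of each odd length
$n\ge3$. Put $\delta=(\beta/2)^{n/2}$. Then $\delta\le\min P$ and
$\delta\le2\beta^{n/2}P(0^n)$.

On each interval $[2j\ell_k,(2j+1)\ell_k)$, let the word $z(t)$ go from $0^n$
to $1^n$, its $i$-th bit being switched at $t=(2j+1-2^{-i})\ell_k$. On these
intervals replace $P$ by
$$
P+\delta\,(1_{z(t)}-1_{0^n}),
$$
which lies between $P/2$ and $2P$. Do this for every block. The distribution of
the bits up to a given level changes only at vertex heights of that level. At
any height, at most one block has a change or a gluing. So (1)--(5) hold.

The switches respect Kirchhoff's law. It is violated only at the odd multiples
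of $\ell_k$, at levels above $k$, and there $\sigma\lesssim\beta^{n/2}$. By
\eqref{decay}, a block contributes $O(2^{-10n})$ to $\|\sigma\|^2$. Hence
$\|\sigma\|<\infty$.

Let $e$ be an inner edge at the last level of the preceding block, and let
$\psi=\ell_{k+n}\phi$. Between consecutive multiples of $\ell_k$, the function
$\phi$ has increment $0$ along each constant word and increment $1$ along
$z(t)$. Therefore
$$
\fint_{Q_e}\psi'=2^{-n-1}\delta\approx2^{-13n/2},\qquad
\fint_{Q_e}(\psi')^2\lesssim2^{-4n},\qquad|\psi'|\le1 .
$$
Redefine $\psi$ to be $0$ at all vertices not over the interior of $e$. If the
gap before the block is long enough, these estimates persist up to a factor
$2$. For $p\ge2$, choose $s=c\,2^{-5n/2}$ with $c=c(p)$ small. Then
$$
\fint_{Q_e}|1-s\psi'|^p\le1-ps\fint_{Q_e}\psi'+Cs^2\fint_{Q_e}(\psi')^2
\le1-c'2^{-9n}.
$$
The sum of $2^{-9n}$ over all blocks diverges. Iterating \eqref{subadd} gives
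$\C_p(Q_e)=0$ for every $p\ge2$, so $X$ is not a PI space.
\end{example}

\section{Higher dimensions: measures on Euclidean space}\label{s:rn}

We prove Theorem \ref{t:rn}. Every $A_\infty$ weight is in some $A_p$
\cite[Chapter V]{St}, and so supports a $(1,p)$-Poincar\'e inequality
\cite{FKS}. Conversely, let $\mu$ be doubling and satisfy a $(1,p)$-Poincar\'e
inequality, where we may assume $p\ge2$. Constants now depend on $n$, $p$ and
the doubling and Poincar\'e constants. Doubling measures vanish on hyperplanes,
so piecewise affine functions have gradients $\mu$-almost everywhere.

\subsection{The Carleson estimate}
Let $\T_k$ be the standard (Freudenthal--Kuhn) triangulation with vertex set
$2^{-k}\Z^n$. It is invariant under this lattice, and $\T_{k+1}$ refines
$\T_k$. Everything in this subsection applies equally to the translates
$y+\T_k$. For a simplex $T\in\T_k$ and $\xi\in\R^n$, put
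$$
E_T(\xi)=\inf_\psi\fint_T|\xi+\nabla\psi|^p\,d\mu .
$$
Here $\psi$ is continuous, is affine on the simplices of some $\T_N$, and
vanishes outside $T$. The function $E_T$ is convex, and
\begin{equation}\label{rncoercive}
|\xi|^p\lesssim E_T(\xi)\le|\xi|^p .
\end{equation}
For the lower bound, let $|\xi|=1$ and repeat the proof of Lemma
\ref{l:coercive} with $h(x)=\xi\cdot x$. Use the line through the barycenter of
$T$ in direction $\xi$, and continue the chain of balls a distance $Cr$ beyond
$T$ at both ends. The chord has length comparable to the diameter of $T$, and
the line crosses the faces through which it leaves $T$ at angles bounded below.
So the first and last balls miss $T$, and again all but $O(\Lambda)$ of the
dilated balls lie in $T$.

Fix $L$ so that some $T_0\in\T_0$ has a vertex $z_0$ of $\T_L$ in its interior.

\begin{lemma}\label{l:rn}
For each $k\ge0$ and $T\in\T_k$, let $\phi_T$ be a competitor for $T$ which is
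affine on the simplices of $\T_{k+L}$ and has $|\nabla\phi_T|\lesssim1$. Then,
for each $T'\in\T_0$,
$$
\sum_{T\subset T'}\mu(T)\Big|\fint_T\nabla\phi_T\,d\mu\Big|^2\lesssim\mu(T').
$$
\end{lemma}

\begin{proof}
Let $T_i$ be the simplices of $\T_{k+L}$ in $T$. Put $p_i=\mu(T_i)/\mu(T)$,
$s_i=\nabla\phi_T|_{T_i}$ and $\bar s=\sum p_is_i$. Write $E_i=E_{T_i}$ and
$E_*=\sum p_iE_i$. As in \eqref{subadd},
\begin{equation}\label{rnsub}
E_T(\xi)\le\sum p_iE_i(\xi+ts_i)\qquad(\xi\in\R^n,\ t\in\R).
\end{equation}
In particular, $E_T\le E_*$. Put
$$
\Phi_T=\int(E_T+E_T^2)\,e^{-|\xi|}\,d\xi\lesssim1,\qquad
\delta_T=\sum p_i\Phi_{T_i}-\Phi_T .
$$
As in \eqref{gap},
$$
\delta_T\ge\int\Big(E_*-E_T+\sum p_i(E_i-E_*)^2\Big)e^{-|\xi|}\,d\xi .
$$

Let a hat denote convolution in $\xi$ with the standard Gaussian. The function
$\hat E_*$ is convex. By \eqref{rncoercive}, there is a constant $R$ such that
\begin{equation}\label{rnslope}
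\nabla\hat E_*(\xi)\cdot\xi\ge\hat E_*(\xi)-\hat E_*(0)\ge R\qquad(|\xi|=R).
\end{equation}
For $|\xi|\le R$, the Gaussian centered at $\xi$ and its gradient are bounded
by $Ce^{-|\cdot|}$. Hence
$$
\hat E_*(\xi)-\hat E_T(\xi)\lesssim\delta_T,\qquad
\sum p_i|\nabla\hat E_i(\xi)-\nabla\hat E_*(\xi)|^2\lesssim\delta_T .
$$
Inequality \eqref{rnsub} survives convolution. The second derivatives of the
$\hat E_i$ are uniformly bounded on bounded sets. So for $|t|\le1$,
$$
\hat E_T(\xi)\le\hat E_*(\xi)+t\sum p_i\nabla\hat E_i(\xi)\cdot s_i+Ct^2 .
$$
Optimizing in $t$ gives
$|\sum p_i\nabla\hat E_i(\xi)\cdot s_i|^2\lesssim\delta_T$. By the
Cauchy--Schwarz inequality,
$|\nabla\hat E_*(\xi)\cdot\bar s|^2\lesssim\delta_T$. If $\bar s\ne0$, take
$\xi=R\bar s/|\bar s|$. Then \eqref{rnslope} yields
$|\bar s|^2\lesssim\delta_T$. Finally, the sum $\sum\mu(T)\delta_T$ telescopes
along each residue class of $k$ modulo $L$.
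\end{proof}

\subsection{The entropy estimate}

\begin{proof}[Proof of Theorem \ref{t:rn}]
Write $B_\rho=B_\rho(0)$, and normalize so that $\mu(B_1)=1$. Let $\phi$ be the
function which is affine on the simplices of $\T_0$, equals $1$ at $0$, and
vanishes at the other vertices. Then $\int\phi=1$. Put
$$
w_k(z)=2^{kn}\int\phi\big(2^k(x-z)\big)\,d\mu(x).
$$
These functions are $C^1$, and $w_k\,dz\to\mu$ weakly. By doubling,
$w_k(z)\approx2^{kn}\mu(B_{2^{-k}}(z))$.

For $y\in[0,1]^n$ and $j\in\Z^n$, let $T=y+2^{-k}(j+T_0)$ and
$z=y+2^{-k}(j+z_0)$. The function
$\phi_T(x)=2^{-k-L}\phi(2^{k+L}(x-z))$ is a competitor for $T$, and
$$
\mu(T)\Big|\fint_T\nabla\phi_T\,d\mu\Big|^2\approx
2^{-kn}4^{-k}\frac{|\nabla w_{k+L}(z)|^2}{w_{k+L}(z)} .
$$
Put $\phi_T=0$ for the remaining simplices. Apply Lemma \ref{l:rn} to the
triangulations $y+\T_k$, and integrate over $y$. For each $\rho$, this gives
\begin{equation}\label{fisher}
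\sum_{k\ge L}4^{-k}\int_{B_\rho}\frac{|\nabla w_k|^2}{w_k}\,dz\le C(\rho).
\end{equation}

Since $\T_1$ refines $\T_0$, we have $\phi(x)=\sum_j\phi(j/2)\phi(2x-j)$.
Therefore
$$
w_k(z)=\sum_jc_j\,w_{k+1}(z+2^{-k-1}j),
$$
where the finitely many nonzero coefficients $c_j=2^{-n}\phi(j/2)$ are positive
and sum to $1$. The values of $w_{k+1}$ within distance $C2^{-k}$ of $z$ are
comparable. So for $\Psi(s)=s\log s$, Taylor's formula gives
$$
\sum_jc_j\Psi\big(w_{k+1}(z+2^{-k-1}j)\big)-\Psi(w_k(z))\lesssim
4^{-k}\sum_{c_j>0}\int_0^1
\frac{|\nabla w_{k+1}|^2}{w_{k+1}}(z+t2^{-k-1}j)\,dt .
$$
Multiply by a fixed Lipschitz function $\chi$ with
$1_{B_1}\le\chi\le1_{B_2}$, integrate, and move the translations onto $\chi$.
For a suitable $\rho=\rho(n)$ we obtain
$$
\int\chi\Psi(w_{k+1})-\int\chi\Psi(w_k)\lesssim
4^{-k}\int_{B_\rho}\frac{|\nabla w_{k+1}|^2}{w_{k+1}}
+2^{-k}\int_{B_\rho}|\Psi(w_{k+1})| .
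$$
On $B_\rho$ we have $w_{k+1}\lesssim2^{kn}$ and $\int w_{k+1}\lesssim1$. So the
last term is $O((k+1)2^{-k})$. Summing over $k\ge L$, and using \eqref{fisher}
and $\Psi\ge-1$, we find
$$
\sup_k\int_{B_1}w_k\log^+w_k\,dz\lesssim1 .
$$
For every open $E\subset B_1$ and $M>1$, it follows that
$$
\mu(E)\le\liminf_k\int_Ew_k\,dz\le M|E|+\frac{C}{\log M} .
$$
The hypotheses are invariant under translations and dilations. By outer
regularity, therefore,
$$
\frac{\mu(E)}{\mu(B)}\lesssim M\frac{|E|}{|B|}+\frac1{\log M}
$$
for all balls $B$, all Borel sets $E\subset B$ and all $M>1$. Thus the doubling
measure $\mu$ is absolutely continuous, uniformly on all balls. This is the
$A_\infty$ condition; see \cite[Chapter V]{St}.
\end{proof}

\end{document}
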